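\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Annuli of polynomially small width]{A central limit theorem for lattice points in annuli of polynomially small width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bleher and Lebowitz conjectured that the number of lattice points in an annulus of random radius $x\asymp X$ is asymptotically normal whenever the width tends to zero and the area to infinity. The known cases require the width to be $X^{-o(1)}$. We prove the conjecture in measure, for ellipses of typical shape and centre, for all widths down to $X^{-1+\epsilon}$. No moment beyond the fourth is computed. Instead, we show that an ergodic stationary field with diffuse spectrum on the cone over a rational normal curve of degree at least three must be Gaussian.
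\end{abstract}

\maketitle

\section{Introduction}

How is the number of points of a planar lattice in the annulus $x<|z|\le x+\delta$ distributed, when $x\in[X,2X]$ is chosen at random? Bleher and Lebowitz \cite{BL94} conjectured that it is Gaussian as soon as $\delta\to0$ and $X\delta\to\infty$. For $\Z^2$ this is a question about sums of the coefficients of $\zeta_{\mathbb Q(i)}(s)$ over short intervals, and one can ask the same for any $L$-function.

The variance has been studied for polynomially small widths, for instance in \cite{BL95}, and for annuli with a random centre in \cite{CLM,CGG}. Normality has been established only for $\delta=X^{-o(1)}$. In that range it was proved by Hughes and Rudnick \cite{HR} for $\Z^2$ and by Wigman \cite{Wig1,Wig2} for generic lattices. Lester and Yesha \cite{LY} treated the divisor function and Hecke eigenvalues, and Leung \cite{Leu}, conditionally, $L$-functions of any degree. The theorem of Kowalski and Ricotta \cite{KR} on arithmetic progressions has the analogous restriction.

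All of these works compute every moment of a dual sum. For an annulus, this sum has the shape
\begin{equation}\label{eq:dual}
\delta\sum_{|k|\asymp1/\delta}e(k\cdot\alpha+x|k|),
\end{equation}
where $\alpha$ records the centre. If $\delta=X^{-\theta}$ with $\theta>0$ fixed, only finitely many moments are within reach. Merely bounding all of them would give essentially square-root cancellation in \eqref{eq:dual} at every point.

In this paper we obtain normality for every $0<\theta<1$, when the lattice and the centre are typical. Small changes of the radius, the centre and the lattice multiply the terms of \eqref{eq:dual} by $e(\delta|k|q(\arg k))$, where $q$ is a trigonometric polynomial of degree two. As a function of $q$, the sum converges to a stationary field on $\R^5$ whose spectrum lies on a two-dimensional cone. We prove that such a spectrum, together with a fourth moment bound, forces the field to be Gaussian.

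The prototype of such a statement is the theorem of Foia\c s and Str\u atil\u a \cite{FS} on Kronecker sets. Our cone is far from being a Kronecker set, and the proof is different. It borrows the comparison of nearby orbits from Ratner \cite{Rat}, the averaging argument of Golse, Lions, Perthame and Sentis \cite{GLPS}, and the commutator argument of Bieberbach and Zassenhaus \cite{Zas}. The passage from an exponential sum to a local random field is in the spirit of Bourgain \cite{Bou}.

\medskip
\noindent\textit{Notation.} We write $e(y)=e^{2\pi iy}$. The symbols $O$, $o$, $\ll$ and $\asymp$ have their usual meanings, and $C$ denotes a constant that may change from line to line. The transpose of $L$ is $L^T$, and the annihilator of a subspace $\cN$ is $\cN^\perp$. All measures are completed, so that projections of Borel sets are measurable.

\section{Definitions}

For $\gamma\in SL_2(\R)$ and $\alpha\in\R^2/\Z^2$, let $\Lambda=\gamma(\Z^2+\alpha)$ and
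\[
\Delta_\Lambda(x):=\#\{z\in\Lambda:|z|\le x\}-\pi x^2 .
\]

Fix an integer $D\ge3$, and let $V$ be the space of real polynomials of degree at most $D$. Let $\mathcal C\subset V^*$ be the cone of functionals $\chi:q\mapsto\eta q(t)$ with $\eta\ne0$ and $t\in\R$. We call $t=t(\chi)$ the \emph{direction} of $\chi$. Any four points of $\mathcal C$ with distinct directions are linearly independent.

A \emph{system} is a measure-preserving action $(T_v)_{v\in V}$ on a standard probability space $(\Omega,\mu)$. A \emph{field} is a real function $u\in L^2(\mu)$, identified with the stationary process $T_vu:=u\circ T_v$. A \emph{copy} of $u$ is a field, in any system, with the same law as a process. We write $u_E$ for the spectral projection of $u$ to a Borel set $E\subset V^*$.

A field $u$ is \emph{diffuse} if there is a finite measure $\nu$ on $\mathcal C$, giving mass zero to each direction, such that
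\begin{equation}\label{eq:diffuse}
\Big\|\sum_jc_jT_{v_j}u\Big\|_4\le\Big\|\sum_jc_je(\chi(v_j))\Big\|_{L^2(\nu)}
\end{equation}
for all finite sums with $c_j\in\mathbb C$. The spectral measure of $u$ is then at most $\nu$, and $\|u_E\|_4^2\le\nu(E)$. The diffuse fields of a system form a real vector space.

\section{Main result}

\begin{theorem}\label{thm:main}
Fix $\epsilon>0$, and let $\delta=\delta(X)$ satisfy $\delta\to0$ and $\delta\ge X^{-1+\epsilon}$. Then, as $X\to\infty$,
\[
\sup_{y\in\R}\left|\frac1X\operatorname{meas}\Big\{x\in[X,2X]:\frac{\Delta_\Lambda(x+\delta)-\Delta_\Lambda(x)}{\sqrt{2\pi x\delta}}\le y\Big\}-\frac1{\sqrt{2\pi}}\int_{-\infty}^ye^{-t^2/2}\,dt\right|\longrightarrow0
\]
in probability, for every absolutely continuous distribution of $(\gamma,\alpha)$.
\end{theorem}

We deduce this from the case $D=4$ of a rigidity theorem.

\begin{theorem}\label{thm:rigid}
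Let $D\ge3$. Every diffuse field in an ergodic system is a Gaussian process.
\end{theorem}

\begin{remark}
Some condition on $D$ is needed. Quadratic Weyl sums lead to a field with spectrum on a parabola, and their limit law is not Gaussian \cite{CM}.
\end{remark}

\begin{example}
The squared lengths of the points of $\Lambda$ are the frequencies of a shifted Epstein zeta function, which has degree two. Taking $\delta=X^{-\theta}$, Theorem \ref{thm:main} shows that its coefficient sums over intervals $[y,y+H]$ with $H\asymp y^{(1-\theta)/2}$ are typically normal. Every exponent strictly between $0$ and $1/2$ is covered.
\end{example}

\begin{example}
The numbers $4\pi^2|z|^2$, $z\in\Lambda$, are the eigenvalues of a flat torus with a magnetic flux. Thus, for a typical torus and flux, the number of levels in a window of length between $E^\epsilon$ and $o(\sqrt E)$ at energy $E$ has Gaussian fluctuations, with variance equal to the mean.
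\end{example}

The proof of Theorem \ref{thm:rigid} runs as follows. A counterexample yields a system whose ergodic self-joinings near the diagonal form a Lie group (Section \ref{sec:lie}). In its Lie algebra we find an abelian subalgebra $A$ (Section \ref{sec:alg}) along which nearby orbits can separate only linearly (Section \ref{sec:drift}). It follows that two independent orbits stay close forever with positive probability, after a linear change of time. A commutator argument shows that this is impossible (Section \ref{sec:end}).

\section{Preliminaries}

We use standard facts on joinings, direct integrals and semialgebraic sets, and the mean, pointwise and maximal ergodic theorems for $\R^m$. We also need two specific results.

\emph{The Gleason--Yamabe theorem} (see \cite{Tao}). For every neighbourhood $U$ of the identity in a locally compact group, there is an open subgroup with a compact normal subgroup contained in $U$, such that the quotient is a Lie group.

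\emph{The Branton--Sargos bound} (\cite{BS}; see \cite[Chapter 5]{Bor}). Suppose $|f''|\asymp\lambda$ on an interval of length $M$, and $0<\eta<1/4$. Then the number of integers $m$ in the interval for which $f(m)$ is within $\eta$ of an integer is
\begin{equation}\label{eq:BS}
\ll M\lambda^{1/3}+M\eta+(\eta/\lambda)^{1/2}+1 .
\end{equation}

\begin{lemma}\label{lem:wick}
Let $u_1,\dots,u_4$ be diffuse fields in a system with invariant $\sigma$-algebra $\cI$, and put $O_{ij}=\E(u_iu_j\mid\cI)$. Then
\[
\E(u_1u_2u_3u_4\mid\cI)=O_{12}O_{34}+O_{13}O_{24}+O_{14}O_{23}.
\]
If the system is ergodic, then $\|f\|_4\le2\|f\|_2$ on the closed complex span of its diffuse fields. In general, a diffuse field is diffuse on almost every ergodic component.
\end{lemma}

\begin{proof}
Take one $\nu$ for all four fields. Partition $\R$ into finitely many intervals $I$ with $\nu\{t\in I\}\le\epsilon$. Up to an arbitrarily small error in $L^4$, we have $u_i=\sum_I(u_i)_{K_I}$ with compact symmetric sets $K_I\subset\{t\in I\}$. Now expand the product, and recall that the spectrum of a product lies in the sum of the spectra.

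By linear independence, a term in which some interval occurs exactly once has no invariant part. For $I\ne J$ the sets $K_I+K_I$ and $K_J+K_J$ meet only at $0$. Hence the invariant part of a term with two pairs is the product of the invariant parts of the pairs. The terms with four equal intervals, on either side of the formula, have total $L^1$-norm $\ll\sum\nu(K_I)^2\ll\epsilon$. This proves the formula, and with it the second assertion.

Apply the formula to a countable dense set of combinations of translates of $u$. We find that \eqref{eq:diffuse} holds on almost every component with $\nu=4\sigma'$, where $\sigma'$ is the spectral measure on that component. The mean of $\sum_I\sigma'\{t\in I\}^2$ is at most $\sum_I\nu\{t\in I\}^2\ll\epsilon$. So almost surely $\sigma'$ charges no direction.
\end{proof}

A measurable family of subspaces $\cN_\chi\subset\R^m$, indexed by a probability space with measure $\sigma$, is \emph{transversal} if $\sigma\{\chi:\zeta\in\cN_\chi\}=0$ for every $\zeta\ne0$. We say that $\zeta$ is \emph{$\eta$-close} to $\cN$ if $\operatorname{dist}(\zeta,\cN)\le\eta|\zeta|$.

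\begin{lemma}\label{lem:trans}
Given a transversal family and $\epsilon>0$, there is $\eta>0$ with the following properties.
\begin{enumerate}
\item[(i)] Each $\zeta\neq0$ is $\eta$-close to $\cN_\chi$ only for a set of $\chi$ of measure at most $\epsilon$.
\item[(ii)] Let $\tau$ run over disjoint sets, and let $f_\tau$ be vectors in a unitary representation of $\R^m$ with $\|f_\tau\|\ll\sigma(\tau)$. Suppose that the spectral measure of $f_\tau$ is carried by non-zero vectors that are $\eta$-close to $\cN_\chi$ for all $\chi\in\tau$. Then $\|\sum f_\tau\|^2\ll\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from compactness of the unit sphere. The Cauchy--Schwarz inequality at each frequency then gives $\|\sum f_\tau\|^2\le\epsilon\sum\|f_\tau\|^2/\sigma(\tau)$.
\end{proof}

Finally, we attach tangent spaces to an arbitrary finite measure on the dual $A^*$ of a real vector space $A$. By induction on dimension, the measure is a countable sum of mutually singular parts. Each part lives on an irreducible real algebraic set $\mathcal W_i$ and gives mass zero to its proper algebraic subsets. Almost every $\chi$ is a smooth point of its set $\mathcal W_i$, and we denote the tangent space there by $\cN^A_\chi$. Semialgebraic subsets of $\mathcal W_i$ of smaller dimension are null for the $i$-th part. Hence a semialgebraic function is, at almost every point of its domain, defined and smooth on a neighbourhood in $\mathcal W_i$.

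Let $H$ be the closed group of all $L\in GL(A)$ such that $L^T$ preserves every $\mathcal W_i$. A vector field that is tangent to $\mathcal W_i$ on a Zariski dense set preserves the ideal of $\mathcal W_i$. So the Lie algebra of $H$ is
\begin{equation}\label{eq:h}
\fh=\{B\in\operatorname{End}A:\ B^T\chi\in\cN^A_\chi\text{ for almost every }\chi\}.
\end{equation}

\section{Second and fourth moments}\label{sec:mom}

Let $\delta$ be as in Theorem \ref{thm:main}, and put $N=1/\delta$ and $Y=N^{-1-\epsilon/2}$. Then $XY\ge N^{\epsilon/2}$. In this section $(x/X,\gamma)$ is random, with a fixed smooth compactly supported density on $(0,\infty)\times SL_2(\R)$, and $\alpha$ is uniform and independent of it. Write $k^\gamma=(\gamma^T)^{-1}k$ and
\[
F(w):=\delta\sum_{k\in\Z^2\setminus\{0\}}w(\delta k^\gamma)\,e(k\cdot\alpha+x|k^\gamma|).
\]

To non-zero vectors with $k_1+k_2=k_3+k_4$ we attach the functional
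\[
\ell(\phi)=\phi(k_1)+\phi(k_2)-\phi(k_3)-\phi(k_4)
\]
on functions that are positively homogeneous of degree one. Let $\|\ell\|$ be its norm with respect to the $C^3$-norm on the unit circle.

\begin{lemma}\label{lem:count}
There are $o(N^4)$ such quadruples in $\Z^2$ with $|k_i|\asymp N$, $k_3\notin\{k_1,k_2\}$ and $\|\ell\|\le Y$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the largest angle between two of the vectors. If $\varrho>0$, they split into two groups at angular distance at least $\varrho/3$. Take an angular cutoff of $C^3$-norm $O(\varrho^{-3})$ that isolates the smaller group. Multiply it by $|k|$ or by a coordinate of $k$, and apply $\ell$. The first test shows that either $N\ll Y\varrho^{-3}$, or the splitting pairs $k_3$ with $k_1$ or $k_2$. In the latter case we use the second test. In both cases,
\begin{equation}\label{eq:near}
1\le\min(|k_3-k_1|,|k_3-k_2|)\ll Y\varrho^{-3}.
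\end{equation}
Thus $\varrho\ll N^{-1/3}$. After a rotation by a multiple of $\pi/2$, we have $k_i=(m_i,n_i)$ with $|n_i|\le2m_i$.

Put $s=(m,n)=k_1+k_2$ and $\kappa_i=|\det(k_i,s)|/\sqrt{m_i(m-m_i)}$. We have
\[
\frac{n_1^2}{m_1}+\frac{n_2^2}{m_2}=\frac{n^2+\kappa_1^2}{m},
\]
and likewise for $k_3,k_4$. Applying $\ell$ to a cutoff of the function $(m,n)\mapsto n^2/m$ gives $\kappa_3^2=\kappa_1^2+O(NY)$. If $d=\gcd(m,n)$, then $\det(k,s)$ is a multiple of $d$, and each value is taken by $O(d)$ vectors $|k|\ll N$. Hence the quadruples with $\kappa_1\ll\sqrt{NY}$ number
\[
\ll\sum_s\big(d+N\sqrt{NY}\big)^2\ll N^3+N^5Y .
\]

Next let $\kappa_1\asymp K$, where $K$ exceeds a large multiple of $\sqrt{NY}$. Then $1/N\ll K\ll N\varrho\ll N^{2/3}$, and there are $O(N^3K)$ pairs $(s,k_1)$. For each pair, $n_3$ is within $O(NY/K)$ of one of the two functions
\[
\big(nm_3\pm\kappa_1\sqrt{m_3(m-m_3)}\big)/m
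\]
of $m_3$. Their second derivatives have size $\asymp K/N^2$. By \eqref{eq:near}, $m_3$ lies in two intervals of length $\ll\min(N,N^2K^{-3})$. By \eqref{eq:BS}, the number of quadruples is
\[
\ll N^{7/3}K^{4/3}\min(N,N^2K^{-3})+N^5Y+N^4\sqrt{NY}+N^3K\ll N^{34/9}+N^{4-\epsilon/4}.
\]
It remains to sum over $O(\log N)$ dyadic values of $K$.
\end{proof}

\begin{proposition}\label{prop:mom}
For fixed $w\in C_c^\infty(\R^2\setminus\{0\})$, we have
\[
\E|F(w)|^2\to\|w\|_2^2,\qquad\E|F(w)|^4\to2\|w\|_2^4 .
\]
\end{proposition}

\begin{proof}
After averaging over $\alpha$, the second moment is a Riemann sum, and the fourth is a sum over $k_1+k_2=k_3+k_4$. The terms with $k_3\in\{k_1,k_2\}$ give $2\|w\|_2^4+o(1)$. Each other term is $\delta^4$ times an integral over $P=(x/X)(\gamma^T)^{-1}\in GL_2^+(\R)$. Its amplitude is uniformly smooth, and its phase is $Xf(P)$ with $f(P)=\ell(|P\,\cdot|)$.

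All derivatives of $f$ are $O(\|\ell\|)$, and we claim that $|\nabla f|\gg\|\ell\|$. Let $\phi$ have norm one. Newton interpolation gives a trigonometric polynomial of degree at most two, with bounded coefficients, that agrees with $\phi\circ P^{-1}$ at the four unit vectors $Pk_i/|Pk_i|$. Its homogeneous extension is a linear form plus $(Sz\cdot z)/|z|$, where $S$ is symmetric. Since $\ell$ kills linear forms, $\ell(\phi)$ is the derivative of $f(e^{sS}P)$ at $s=0$. This proves the claim.

Integration by parts now makes the terms with $\|\ell\|>Y$ negligible. The others contribute $o(1)$ by Lemma \ref{lem:count}.
\end{proof}

\section{Reduction to a Lie group}\label{sec:lie}

Until the end of Section \ref{sec:end}, we suppose that Theorem \ref{thm:rigid} is false. A field $\xi$ in an ergodic system is \emph{packed} if there is $\rho>0$ with the following property. For every $\epsilon>0$ there is $K$ such that no ergodic system contains $K$ copies of $\xi$ whose mutual $L^2$-distances all lie in $[\epsilon,\rho]$.

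\begin{lemma}\label{lem:packed}
There is a non-zero packed diffuse field.
\end{lemma}

\begin{proof}
Put $\varphi(\xi)=e^{\|\xi\|_2^2/2}\,\E e^{i\xi}$. Some real combination $\xi_0$ of translates of a counterexample has $\varphi(\xi_0)\ne1$. Let $\sigma_0$ be its spectral measure. Choose $c>0$ such that
\[
\Psi(\xi):=|\varphi(\xi)-1|-c\|\xi\|_2^2
\]
is positive at $\xi_0$. We maximize $\Psi$ over all diffuse fields in ergodic systems with spectral measure at most $\sigma_0$.

These fields all satisfy \eqref{eq:diffuse} with $\nu=4\sigma_0$. A maximizing sequence therefore has a subsequence converging in finite-dimensional distributions to a diffuse field, and the covariances converge too. By Lemma \ref{lem:wick}, the average of the translates of $\xi\,T_v\xi$ against a probability density $\kappa$ on $V$ has variance at most
\[
2\iint|\widehat\kappa(\chi-\chi')|^2\,d\sigma_0(\chi)\,d\sigma_0(\chi').
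\]
This bound passes to the limit, and it tends to zero as $\kappa$ spreads out. So almost all ergodic components of the limit have the same covariance. They are diffuse, and one of them is a maximizer $\xi$. Since $\Psi(\xi)>0$, we have $\xi\ne0$.

Suppose that $\xi$ is not packed. By Ramsey's theorem, for arbitrarily small $\rho$ and large $K$, some ergodic system contains copies $\xi_1,\dots,\xi_K$ whose squared distances all equal $2\beta(1+O(1/K))$, where $0<\beta\le\rho^2$. Let $\bar\xi$ be their mean, which is an admissible field, and put $\zeta_i=\xi_i-\bar\xi$. Then
\[
\langle\zeta_i,\zeta_j\rangle=\beta\,1_{i=j}+O(\beta/K),\qquad\|\bar\xi\|_2^2=\|\xi\|_2^2-\beta+O(\beta/K).
\]
Lemma \ref{lem:wick} gives $\|K^{-1}\sum\zeta_i^2-\beta\|_2\ll\beta K^{-1/2}$ and $\E|\zeta_i|^3\ll\beta^{3/2}$. Since $\sum\zeta_i=0$, Taylor's formula yields
\[
\E e^{i\xi}=\frac1K\sum_j\E e^{i\bar\xi+i\zeta_j}=(1-\beta/2)\,\E e^{i\bar\xi}+O\big(\beta(\rho+K^{-1/2})\big).
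\]
Thus $\varphi(\bar\xi)=\varphi(\xi)+O(\beta(\rho+K^{-1/2}))$. This gives $\Psi(\bar\xi)>\Psi(\xi)$, a contradiction.
\end{proof}

We let automorphisms act on functions. The \emph{graph} of $z$ is the self-joining in which $f\otimes1=1\otimes zf$ for all $f$.

\begin{proposition}\label{prop:lie}
There are an ergodic system $(\Omega,\mu)$, a Lie group $Z$ of automorphisms containing the maps $T_v$ in its centre, and a $Z$-invariant closed subspace $\cH\ne0$ of $L^2(\mu)$, with the following properties.
\begin{enumerate}
\item[(i)] $\cH$ consists of limits of diffuse fields and generates the $\sigma$-algebra.
\item[(ii)] An ergodic self-joining sufficiently close to the diagonal is the graph of an element of $Z$. This element tends to the identity as the joining tends to the diagonal.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\xi$ and $\rho$ from Lemma \ref{lem:packed}. Suppose we are given an ergodic system containing $\xi$, a function $f$ in it, and an integer $j$. Pass to an ergodic extension in which the ball of radius $\rho/2$ about $f$ contains as many $1/j$-separated copies of $\xi$ as possible. In any further ergodic extension, every copy in that ball is within $1/j$ of one of these. Do this successively for all $j$ and for a countable dense set of $f$ at every stage, and take the inverse limit. We obtain an ergodic system such that no ergodic extension contains a new copy within $\rho/3$ of an old one.

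Let $\mathcal O$ be the set of copies that can be joined to $\xi$ by a chain of copies with steps shorter than $\rho/3$. It is $V$-invariant, since $V$ is connected. Pass to the factor that it generates. Any two ergodic extensions of this factor have a common ergodic extension, so $\mathcal O$ does not grow in any of them. Let $Z_1$ be the group of automorphisms that commute with $V$ and preserve $\mathcal O$. An ergodic self-joining with $\|\xi\otimes1-1\otimes\xi\|_2<\rho/3$ has $\mathcal O\otimes1=1\otimes\mathcal O$, so it is the graph of an element of $Z_1$.

By packing and induction, the copies reached in a bounded number of steps form a totally bounded set. Hence $\{z\in Z_1:\|z\xi-\xi\|_2\le\rho/4\}$ is compact in the strong operator topology, and $Z_1$ is locally compact. Choose an open subgroup $Z_0$ and a compact normal subgroup $Z_c$ of $Z_0$ such that $Z_0/Z_c$ is a Lie group. We take $Z_c$ so small that the $Z_c$-average of $\xi$ is non-zero and within $\rho/10$ of $\xi$. Let $\cH$ be the space of $Z_c$-fixed vectors in the closed span of $\mathcal O$. Let $(\Omega,\mu)$ be the factor that it generates, and let $Z$ be the quotient of $Z_0$ that acts faithfully there. Then (i) holds.

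Consider ergodic self-joinings of $\Omega$ that tend to the diagonal, and lift them to ergodic self-joinings of the larger system. The lifts are eventually graphs of elements $z_j$ of the compact set above. A limit point $z$ fixes $\cH$ pointwise. Along a subsequence, $z_jz^{-1}$ therefore induces the same joining on $\Omega$ as $z_j$, tends to the identity, and eventually lies in $Z_0$. This proves (ii).
\end{proof}

We fix these objects, and realize $Z$ by a continuous action on a compact metric space $\Omega$ (see \cite{Zim}). Let $\fz$ be its Lie algebra. Choose a smooth unit vector $\Phi\in\cH\otimes\ell^2$ whose coordinates span a dense subspace of $\cH$. Then
\begin{equation}\label{eq:bilip}
\|e^h\Phi-\Phi\|\asymp|h|\qquad\text{for small }h\in\fz,
\end{equation}
and a joining is close to the diagonal exactly when $\|\Phi\otimes1-1\otimes\Phi\|$ is small.

\section{An abelian subalgebra}\label{sec:alg}

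Let $A\subset\fz$ be an abelian subalgebra. The vector space $W=V\oplus A$ acts on $\Omega$, and we write $T_a$ for the action of $a\in A$. Let $\sigma$ be the spectral measure of $\Phi$ on $W^*$. We write $\chi=(\chi_V,\chi_A)$ and $t(\chi)=t(\chi_V)$. The distribution of $t(\chi)$ has no atoms.

The complexification of $\cH$ is a direct integral of spaces $\cH_\chi$. The centralizer of $A$ in $Z$, whose Lie algebra we call $\fz_A$, acts on almost every $\cH_\chi$. Let $\fk_\chi$ be the Lie algebra of the kernel of this action. It is an ideal of $\fz_A$, and no non-zero element lies in almost every $\fk_\chi$.

Let $\cN^V_\chi$ be the tangent plane of $\mathcal C$ at $\chi_V$. Define $\cN^A_\chi$, $H$ and $\fh$ as in Section 4, using the distribution of $\chi_A$. A linear map $A\to\fz_A$ is \emph{tangential} if it sends $(\cN_\chi^A)^\perp$ into $\fk_\chi$ for almost every $\chi$. We use the same word for maps on $V$, with $\cN^V_\chi$ in place of $\cN^A_\chi$, and for bilinear maps that are tangential in each variable.

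\begin{proposition}\label{prop:A}
One can choose $A\ne0$ with the following properties.
\begin{enumerate}
\item[(i)] Each non-zero $\zeta\in A^*$ determines a finite set $S(\zeta)\subset\R$ such that $\zeta\in\cN^A_\chi\cup\{\chi_A\}$ implies $t(\chi)\in S(\zeta)$. This holds for all $\chi$ outside a null set that is independent of $\zeta$.
\item[(ii)] Every tangential bilinear map on $A\times A$ or $V\times A$ vanishes.
\item[(iii)] Every tangential linear map on $A$ takes values in $A$ and belongs to $\fh$.
\item[(iv)] In every $W$-invariant self-joining, the $V$-invariant part of $u\otimes u'$ is $W$-invariant, for all $u,u'\in\cH$.
\end{enumerate}
\end{proposition}

Taking $A=0$ for the moment, we say that a polynomial $\Theta\in\fz[s]$ has \emph{order} $n$ if it is divisible by $(s-t(\chi))^n$ modulo $\fk_\chi$, for almost every $\chi$. If its coefficients lie in $\fz_A$ for some other $A$, we may equally test this on the finer decomposition over $W^*$.

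\begin{lemma}\label{lem:order}
There is a largest order $n$ of a non-zero polynomial, and $n\ge D$. Suppose that $\Theta\in\fz[s_1,s_2]$ is divisible modulo almost every $\fk_\chi$ by $(s_1-t(\chi))^{n_1}(s_2-t(\chi))^{n_2}$, where $n_1+n_2>n$. Then $\Theta=0$.
\end{lemma}

\begin{proof}
The polynomial $G_V(s)=(\,\cdot-s)^D\in V[s]$ gives order $D$. Suppose that the coefficients of a polynomial span a space of dimension $r\ge1$. Its Wronskian is non-zero, so its derivatives of orders $0,\dots,r-1$ span that space at all but finitely many points. If it had order $r$, the space would lie in almost every $\fk_\chi$. So the orders are less than $\dim\fz$.

If the second assertion failed, we could divide $\Theta$ by the highest possible power of $s_1-s_2$ and put $s_1=s_2$. This would give a non-zero polynomial of order $n_1+n_2$.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $A\subset A'$ be abelian subalgebras, and suppose that (iv) holds for $A$. Suppose also that there is a transversal family $\cN_\chi\subset(A'/A)^*$, indexed by $\chi\in W^*$, with the following property. Outside a null set, any two points of $(V\oplus A')^*$ above $\chi$ differ by an element of $\cN_\chi$. Then (iv) holds for $A'$.
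\end{lemma}

\begin{proof}
We may take $u,u'$ to be coordinates of $\Phi$. Choose finitely many compact subsets $\tau$ of the conull set, of total mass at least $1-\epsilon$. We require that their projections to $W^*$ are disjoint and that $\cN_\chi$ is nearly constant on each. The $W$-invariant part of $u\otimes u'$ equals $\sum f_\tau+O(\sqrt\epsilon)$ in $L^2$, where $f_\tau$ is the $W$-invariant part of $u_\tau\otimes\overline{u'_\tau}$. By Lemma \ref{lem:wick}, $\|f_\tau\|_2\ll\sigma(\tau)$. The spectrum of $f_\tau$ consists of differences of points of $\tau$ above a common $\chi$. By Lemma \ref{lem:trans}, the part of $\sum f_\tau$ that is not $A'$-invariant has norm $O(\sqrt\epsilon)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
Take a non-zero $\Theta$ of the largest order $n$. Lemma \ref{lem:order} gives $[\Theta(s_1),\Theta(s_2)]=0$, so the coefficients of $\Theta$ span an abelian subalgebra $A$. It satisfies (iv) by Lemma \ref{lem:ext}, applied to $0\subset A$ with $\cN_\chi=\{\zeta:\zeta(\Theta(t(\chi)))=0\}$.

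We shall enlarge $A$ while keeping (iv) and the following property, which holds initially with $j=0$ and $G=\Theta$.
\begin{quote}
$(*)$ Let $\mathcal R=\R[\varepsilon_1,\dots,\varepsilon_j]/(\varepsilon_1^2,\dots,\varepsilon_j^2)$. There is $G\in(A\otimes\mathcal R)[s]$, with coefficients spanning $A$, such that for almost every $\chi$ the polynomial $\chi_A(G)$ vanishes to order $n$ at some $\vartheta\in\mathcal R$ with constant term $t(\chi)$.
\end{quote}
Here vanishing to order $n$ means that the derivatives of orders $0,\dots,n-1$ vanish. A \emph{lowest coefficient} of a non-zero polynomial over $\mathcal R$ is a non-zero coefficient of a monomial in the $\varepsilon_i$ of least possible degree. If the polynomial vanishes to some order at $\vartheta$, then each lowest coefficient vanishes to that order at the constant term of $\vartheta$.

We first show that $(*)$ implies (i) and (ii). For $\chi_A\ne0$, the possible constant terms of $\vartheta$ are roots of a lowest coefficient of $\chi_A(G)$, so their number is bounded. We can therefore choose $\vartheta$ from finitely many semialgebraic functions of $\chi_A$, and differentiate at almost every point. For $\zeta\in\cN^A_\chi$ and $\varepsilon^2=0$, we find that
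\begin{equation}\label{eq:lift}
\chi_A(G)+\varepsilon\,\zeta(G)\quad\text{vanishes to order $n$ at}\quad\vartheta+\varepsilon\,d\vartheta(\zeta).
\end{equation}
In particular, $\zeta(G)$ vanishes to order $n-1$ at $\vartheta$. If $\chi_A=0$ is an atom, the tangent space there is zero and these statements are trivial. So (i) holds, with $S(\zeta)$ the set of real roots of a lowest coefficient of $\zeta(G)$.

Let $b\ne0$ be a tangential bilinear map on $A\times A$. Its composition with any functional that vanishes on $\fk_\chi$ lies in $\cN^A_\chi\otimes\cN^A_\chi$. Hence a lowest coefficient of $b(G(s_1),G(s_2))$, taken over $\mathcal R\otimes\mathcal R$, satisfies the hypothesis of Lemma \ref{lem:order} with $n_1=n_2=n-1$. This is a contradiction. For $V\times A$ we use $b(G_V(s_1),G(s_2))$, with $n_1=D-1$ and $n_2=n-1$. In both cases $n_1+n_2>n$ because $n\ge D\ge3$. This proves (ii).

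Now suppose that some tangential linear map $B$ has $B(A)\not\subset A$. Since $\fk_\chi$ is an ideal, the map $(a,a')\mapsto[Ba,Ba']$ is tangential, and so it vanishes. Thus $A'=A+B(A)$ is abelian. The space $B((\cN^A_\chi)^\perp)$ acts trivially on $\cH_\chi$. So for almost every $\chi'\in(V\oplus A')^*$, lying above $\chi$, we have $\chi'\circ B\in\cN^A_\chi$. By \eqref{eq:lift}, property $(*)$ holds for $A'$ with $G+\varepsilon_{j+1}BG$. Property (iv) follows from Lemma \ref{lem:ext} with $\cN_\chi=\{\zeta:\zeta\circ B\in\cN^A_\chi\}$, which is transversal by (i).

Since $\dim\fz<\infty$, the process stops. Every tangential $B$ then maps $A$ into itself and has $B^T\chi_A\in\cN^A_\chi$ almost everywhere. By \eqref{eq:h}, this is (iii).
\end{proof}

We fix this $A$, with a Euclidean norm scaled so that \eqref{eq:bilip} holds on its unit ball. By (i), the family $\cN_\chi:=\cN^V_\chi\times\cN^A_\chi\subset W^*$ is transversal.

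\section{Divergence of nearby orbits}\label{sec:drift}

We first select orbits that equidistribute at every scale. Fix a positive Schwartz function $\kappa(v,a)=\kappa_V(v)\kappa_A(a)$ with Fourier support in the unit ball. Let the weights $w_j$ on $V$ consist of $\kappa_V^2$ and the indicators of rational boxes.

Only countably many vectors $u$ occur in this section. They are the coordinates of $\Phi$, their projections to the sets $\tau$ in Lemma \ref{lem:avg}, and $e^h\Phi$ for $h$ in a countable dense subset of $\fz_A$ containing $0$. Let the functions $\phi_i$ consist of a countable dense set of continuous functions $f$, including $0$, and the functions $|u-f|^4$. When $u$ is vector-valued, so is $f$. By the mean ergodic theorem, for each $k$ there is $S_k\ge k$ such that
\[
\mathcal E_k(\omega):=\sum_{i,j\le k}\Big|\int_V\Big(\phi_i(T_{S_kv}\omega)-\int\phi_i\,d\mu\Big)w_j(v)\,dv\Big|
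\]
has integral at most $k^{-2}$. Call $\omega$ \emph{good} if the mean of $\mathcal E_k(T_a\omega)$ over every ball $|a|\le R$ is at most $1/k$. By the maximal inequality, the other points have measure $O(1/k)$.

Let $\Xi(\omega)=(\Phi(T_{S_kv}\omega))_{|v|\le1}$, with the root mean square norm $|\cdot|$. For a function of $a\in A$, let $\|\cdot\|_R$ denote its root mean square over $|a|\le R$. For an affine map $\psi$ of $A$, put
\[
\mathcal D_R(\omega,\omega';\psi):=\|\Xi(T_a\omega)-\Xi(T_{\psi a}\omega')\|_R .
\]
After discarding an invariant null set, $\Xi$ is continuous along $A$-orbits. Likewise, each of our vectors with compact spectrum restricts on every $W$-orbit to a tempered function whose Fourier transform is supported in that spectrum.

From now on $k\to\infty$. A \emph{regular sequence} is a sequence of maps
\[
p(v,a)=T_{S_kv}T_{\psi(Ra)}\,\omega,\qquad\psi a=La+b,
\]
where $\omega$ is good, $R\to\infty$, $L\in H$, $L\to I$ and $|b|\le R$. Take two regular sequences $p,p'$ with the same $R$. Along a subsequence, the image of Lebesgue measure on $W$ under $g\mapsto(g,p(g),p'(g))$ converges to a measure $dg\otimes J_g$. For almost every $g$, the measure $J_g$ is a $W$-invariant self-joining of $\mu$. By the choice of the $\phi_i$, the convergence extends to quadratic expressions in our vectors $u$. The same applies to any finite number of sequences.

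\begin{lemma}\label{lem:avg}
For almost every $g$, there is a contraction $M_g$ of $\cH$, commuting with $W$, such that $u\otimes u'$ has integral $\langle M_gu,u'\rangle$ on almost every $V$-ergodic component of $J_g$. For almost every $\chi$, the operator $M_g(\chi)$ on $\cH_\chi$ depends only on $g$ modulo $\cN_\chi^\perp$.
\end{lemma}

\begin{proof}
Let $u,u'$ be coordinates of $\Phi$. Let $\epsilon$ run through a sequence tending to zero, and take $\eta\le\epsilon$ from Lemma \ref{lem:trans}. Choose finitely many disjoint compact sets $\tau\subset W^*$, of diameter at most $\epsilon$ and total mass at least $1-\epsilon$. We require each to project into a small neighbourhood of a point of $\mathcal C$, and into a small neighbourhood of a smooth point of the single set $\mathcal W_i$ attached to its points. The frequencies of
\[
U_\tau(g):=u_\tau(p(g))\,\overline{u'_\tau(p'(g))}
\]
have the form
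\[
\big(S_k(\chi_V-\chi'_V),\ R(L^T\chi_A-L'^T\chi'_A)\big),\qquad\chi,\chi'\in\tau .
\]
The maps $L^T$ and $L'^T$ preserve $\mathcal W_i$ and tend to $I$. So both components are multiples of short chords. If the neighbourhoods are small enough and $k$ is large, these frequencies are $\eta/2$-close to $\cN_\chi$ for every $\chi\in\tau$.

By Lemma \ref{lem:wick} and goodness, $\|\kappa U_\tau\|_2\ll\sigma(\tau)$ for large $k$. The frequencies of $\kappa U_\tau$ of length greater than $4/\eta$ are $\eta$-close to $\cN_\chi$. By Lemma \ref{lem:trans}, $\kappa\sum U_\tau$ is within $O(\sqrt\epsilon)$ in $L^2$ of a function with Fourier support in the ball of radius $4/\eta$. These functions converge locally uniformly along a subsequence, to $\Psi$ say. Hence
\[
\iint\Big|\kappa(g)\sum_\tau u_\tau\otimes\overline{u'_\tau}-\Psi(g)\Big|^2\,dJ_g\,dg\ll\epsilon .
\]
The sum over $\tau$ has the same $W$-invariant part as $u\otimes u'$, up to $O(\sqrt\epsilon)$. Letting $\epsilon\to0$, we see that this invariant part is $J_g$-almost surely constant. By Proposition \ref{prop:A}(iv), so is the $V$-invariant part. This proves the first assertion.

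The function $\langle M_gu_\tau,u'_\tau\rangle$ is the weak limit of $U_\tau$, so its frequencies obey the same restriction. Let a test function have Fourier support in a closed ball $\mathcal B$. Its pairing with $g\mapsto\langle M_g(\chi)u(\chi),u'(\chi)\rangle$ is a function of $\chi$. This function has integral zero over each $\tau$ containing a point $\chi$ such that no point of $\mathcal B$ is $\eta$-close to $\cN_\chi$. Letting $\epsilon\to0$, we find that it vanishes for almost every $\chi$ with $\cN_\chi\cap\mathcal B=\emptyset$. Thus the matrix coefficients of $M_g(\chi)$ are bounded functions of $g$ with Fourier support in $\cN_\chi$. Such functions are invariant under $\cN_\chi^\perp$.
\end{proof}

\begin{proposition}\label{prop:drift}
Suppose that $\|\Phi(p)-\Phi(p')\|_{L^2(|g|\le1)}\le\beta+o(1)$, where $\beta$ is sufficiently small. Then, for almost every $g=(v,a)$ with $|g|\le10$, the joining $J_g$ is the graph of
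\[
\exp(h(v)+Ba).
\]
Here $h$ is a $\fz_A$-valued function with $\|h\|_{C^1}\ll\beta$, and $B\in\fh$ satisfies $|B|\ll\beta$.
\end{proposition}

\begin{proof}
Let $d(g)=\|\Phi\otimes1-1\otimes\Phi\|_{L^2(J_g)}$. Then $d^2=\int d_\chi^2\,d\sigma$, where
\[
d_\chi(g)^2=2-2\Re\langle M_g(\chi)\Phi(\chi),\Phi(\chi)\rangle\in[0,4].
\]
Each $d_\chi$ is invariant under $\cN_\chi^\perp$. If $d(g)$ is small, Lemma \ref{lem:avg} and Proposition \ref{prop:lie} show that almost all $V$-ergodic components of $J_g$ are the graph of one element $e^{y(g)}$, with $|y(g)|\asymp d(g)$. Since $J_g$ is $A$-invariant, $y(g)\in\fz_A$.

There is a fixed set $E$ of nearly full measure such that, for almost every $g$,
\begin{equation}\label{eq:K}
d(g)\ll\int_Ed_\chi(g)\,d\sigma,\qquad d_\chi(g)\ll d(g)\quad(\chi\in E).
\end{equation}
When $d(g)$ is below a suitable constant, this follows from $e^y\Phi-\Phi=y\Phi+O(|y|^2)$, the bound $d_\chi\le\|(y\Phi)(\chi)\|$, and $\dim\fz<\infty$. Above that constant it follows from $d_\chi\le2$, once $E$ is large enough.

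Let $s(r)$ be the essential supremum of $d$ on $|g|\le r$. By Lemma \ref{lem:trans}(i), given $\epsilon>0$ there is $c<1$ with the following property. For $|g|\le r$, the affine space $g+\cN_\chi^\perp$ meets the open ball of radius $cr$, except for a set of $\chi$ of measure at most $\epsilon$. So \eqref{eq:K} gives $s(r)\ll s(cr)+\epsilon s(r)$. Taking $\epsilon$ small and iterating, we obtain $s(20)\ll s(1/2)$.

Next let $m=\dim W$, and let $\nu_\chi$ be the uniform probability measure on the ball of radius $1/(2m)$ in $\cN_\chi^\perp$. Since $d_\chi=\nu_\chi*d_\chi$, we have $d\ll\int\nu_\chi*d\,d\sigma$ by \eqref{eq:K}. Iterate this $m$ times. By transversality, the spaces $\cN_{\chi_1}^\perp,\dots,\cN_{\chi_m}^\perp$ almost surely span $W$, and then $\nu_{\chi_1}*\dots*\nu_{\chi_m}$ has a bounded density. Discarding a set of tuples of small measure, we get $s(1/2)\le O_\epsilon(\beta)+\epsilon s(1)$ for any $\epsilon>0$. Therefore $s(20)\ll\beta$.

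Thus $y(g)$ is defined and is $O(\beta)$ on $|g|\le20$. Let $\mathcal L$ be the space of linear maps $W\to\fz_A$ that send $\cN_\chi^\perp$ into $\fk_\chi$ for almost every $\chi$. By finite dimensionality, it suffices to impose this condition on a set of sufficiently large measure. We choose that set so that the kernel of the action on $\cH_\chi$ coincides with $\exp\fk_\chi$ in one fixed exponential chart. As $\fk_\chi$ is an ideal, the Baker--Campbell--Hausdorff formula shows that $y$ modulo $\fk_\chi$ is invariant under $\cN_\chi^\perp$ for these $\chi$. So the distributional derivative of $y$ takes values in $\mathcal L$.

This is a linear system with constant coefficients. It is elliptic: if $\zeta\otimes y_0\in\mathcal L$ with $\zeta\ne0$, then transversality puts $y_0$ in almost every $\fk_\chi$, so $y_0=0$. Hence $y$ is smooth, with $C^1$-norm $O(\beta)$ on $|g|\le10$. Its second derivatives on $A\times A$ and $V\times A$ are tangential, so they vanish by Proposition \ref{prop:A}(ii). Its derivative along $A$ is then a constant tangential map $B$, which lies in $\fh$ by Proposition \ref{prop:A}(iii).
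\end{proof}

We shall use the following finitary consequences. They hold along every regular sequence, so the terms $o(1)$ are uniform.

\begin{lemma}\label{lem:fin}
\textup{(i)} Let $\psi,\psi'$ define regular sequences with the same $\omega$, and suppose that $\Delta:=\max_{|a|\le R}|\psi a-\psi'a|\le1$. Then
\[
\Delta/C-o(1)\le\|\Xi(T_{\psi a}\omega)-\Xi(T_{\psi'a}\omega)\|_R\le C\Delta+o(1).
\]

\textup{(ii)} Given $\lambda_1>0$, there are maps $\Xi_i$ on $\Omega$, whose number is finite and independent of $k$, with the following property. Let $\beta>0$ be small and fixed, and let $k$ be large. Suppose that $\omega,\omega'$ are good, $R\ge k$, $L\in H$, $|L-I|\le2/k$ and $\mathcal D_R(\omega,\omega';L)\le\beta$. Then there are $L'\in H$ with $|L'-L|\le C\beta/R$, an index $i$, and a $C$-Lipschitz function $d_*$ with $d_*(0)\le C\beta$, such that for all $c\in A$ with $|c|\le1$,
\begin{gather}
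\big\|\,|\Xi(T_a\omega)-\Xi(T_{L'a+c}\omega')|-d_*(c)\big\|_{4R}=o(1),\label{eq:flat}\\
\|\Xi(T_a\omega)-\Xi_i(T_{L'a+c}\omega')\|_{4R}\le\lambda_1+C|c|.\label{eq:net}
\end{gather}
\end{lemma}

\begin{proof}
In (i), $J_{v,a}$ is the graph of the translation by $\lim(\psi(Ra)-\psi'(Ra))$. The claim follows from \eqref{eq:bilip}.

In (ii), take $h$ and $B$ from Proposition \ref{prop:drift}, and put $L'=Le^{B/R}$. For $c$ convergent, the new limit joinings are the graphs of $e^{h(v)-c}$. Let $d_*(c)^2$ be the mean of $\|e^{h(v)-c}\Phi-\Phi\|^2$ over $|v|\le1$. The quantity $|\Xi(T_a\omega)-\Xi(T_{L'a+c}\omega')|^2$ is an average over a $V$-ball of radius $S_k$. Up to $o(1)$ in mean, we may first average its integrand over $V$-balls of any fixed radius. Graph joinings are $V$-ergodic, so the mean ergodic theorem gives \eqref{eq:flat}.

Finally, the $C^1$ bound provides finitely many step functions $h_i$, with values in our countable dense set, that approximate all possible $h$ uniformly to any given accuracy. We put $\Xi_i(\omega)=((e^{h_i(v)}\Phi)(T_{S_kv}\omega))_{|v|\le1}$, which gives \eqref{eq:net}.
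\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:end}

Fix a sufficiently small $\epsilon>0$, and let $k$ be large. Let $P_\infty$ be the set of pairs $(\omega,\omega')$, with $\omega$ good, such that
\[
\limsup_{R\to\infty}\mathcal D_R(\omega,\omega';L)\le\epsilon\qquad\text{for some }L\in H\text{ with }|L-I|\le2/k .
\]
The two propositions below contradict each other, which proves the theorem.

\begin{proposition}\label{prop:pos}
We have $(\mu\times\mu)(P_\infty)>0$.
\end{proposition}

\begin{proof}
Suppose not. Choose constants $\epsilon_1,\lambda,\lambda_1$, independent of $k$. Here $\epsilon_1$ is small in terms of $\epsilon$, $\lambda$ in terms of $\epsilon_1$, and $\lambda_1$ in terms of $\lambda$. A \emph{scale} is a number $2^jk$ with $j\ge0$. Balls about a point are taken in its $A$-orbit.

\emph{Step 1: a supply of close pairs.} For good $\omega$, let $\mathcal B(\omega,R)$ be the set of good $\omega'$ for which some $L\in H$ with $|L-I|\le1/k$ satisfies
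\[
\mathcal D_r(\omega,\omega';L)\le\lambda\qquad\text{for all }r\le R .
\]
By separability, $\mathcal B(\omega,k)$ has positive measure for almost every good $\omega$. As $R\to\infty$ these sets decrease. By compactness in $L$, their intersection lies in a section of $P_\infty$, so it is null for almost every $\omega$.

Call a good point \emph{$R$-heavy} if $\mu(\mathcal B(\omega,R))>m_0$. We choose $m_0=m_0(k)>0$ so that the $k$-heavy points have measure $1-o(1)$. Put $c_0=2^{-\dim A}/4$. By the maximal inequality, all $\omega_0$ outside a set of measure $o(1)$ have a last scale $R$ at which the $R$-heavy points have density at least $c_0$ in the ball of radius $2R$ about $\omega_0$. Each such heavy point $\omega$ has the following property, with $R(\omega)=R$:
\begin{quote}
$\omega$ is $R(\omega)$-heavy, and at every larger scale $R'$ the $R'$-heavy points have density at most $1/4$ in the ball of radius $R'$ about $\omega$.
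\end{quote}
By the maximal inequality again, the points with this property have measure $\gg1$. We keep those for which the good points have density at least $9/10$ in every ball about $\omega$, losing measure $O(1/k)$. Let $P$ consist of the pairs $(\omega,\omega')$ with such $\omega$ and with $\omega'\in\mathcal B(\omega,R(\omega))$. Then
\begin{equation}\label{eq:P}
(\mu\times\mu)(P)\gg m_0,\qquad|\Xi(\omega)-\Xi(\omega')|\le\lambda\quad\text{on }P .
\end{equation}

\emph{Step 2: following a pair.} Given a pair in $P$, apply Lemma \ref{lem:fin}(ii) at scale $R(\omega)$. This gives $d_*(0)\le C\lambda<\epsilon_1$. Whenever $d_*(0)\le\epsilon_1$, we have $\mathcal D_{2R}(\omega,\omega';L')\le2\epsilon_1$ by \eqref{eq:flat}, and we apply the lemma again at scale $2R$. The corrections to $L$ are $O(\epsilon_1/R)$, so $|L-I|\le2/k$ throughout.

If this never stops, the linear maps converge, and Lemma \ref{lem:fin}(i) shows that the pair lies in $P_\infty$. So almost every pair in $P$ has an \emph{exit scale} $R>R(\omega)$. There \eqref{eq:flat} and \eqref{eq:net} hold for some $L'$ and $i$, with $d_*(0)>\epsilon_1$. Discarding half of $P$, we may assume that the exit scales are bounded. We then fix the most frequent index $i$ and discard the other pairs. The bounds \eqref{eq:P} persist.

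\emph{Step 3: an upper bound.} Let $Q$ be the set of pairs $(\omega_1,\omega_1')$ for which there are a scale $R_1$ and $L_1\in H$ with $|L_1-I|\le2/k$, such that $\omega_1$ is good but not $R_1$-heavy, and
\begin{equation}\label{eq:Q}
\|\Xi(T_a\omega_1)-\Xi_i(T_{L_1a}\omega_1')\|_r\le\lambda/4\qquad(r\le2R_1).
\end{equation}
Suppose that $(\omega_2,\omega_1')$ also satisfies this, with data $R_2\ge R_1$ and $L_2$. The triangle inequality gives
\begin{equation}\label{eq:tri}
\mathcal D_r(\omega_1,\omega_2;L_2^{-1}L_1)\le\lambda\qquad(r\le R_1).
\end{equation}
Fix $\omega_1'$, and divide the possible linear maps into $O(1)$ cells of diameter $1/(10k)$. In each cell choose $\omega_1$ with the least scale $R_1$. By \eqref{eq:tri}, all other first coordinates belonging to that cell lie in $\mathcal B(\omega_1,R_1)$. This set has measure at most $m_0$. Hence
\begin{equation}\label{eq:Qbound}
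(\mu\times\mu)(Q)\ll m_0 .
\end{equation}

\emph{Step 4: a covering argument.} Parametrize an orbit of $A\times A$ on $\Omega\times\Omega$ by the group, and regard $P$ and $Q$ as subsets of $A\times A$. Let $y\in P$ have exit data $R$ and $L'$. Consider the tube
\[
\{y+(a,L'a+c):|a|\le R,\ |c|\le\lambda_1\}.
\]
Its \emph{core} is the set of its points that satisfy the conditions defining $Q$ with the data $R$ and $L'$. Heavy first coordinates account for at most $1/4$ of the tube, and first coordinates that are not good for at most $1/10$. By \eqref{eq:net} and the Hardy--Littlewood maximal inequality, \eqref{eq:Q} fails on a proportion $O(\lambda_1^2/\lambda^2)$. So the core fills at least half of the tube.

Suppose that this core meets the core of $\tilde y\in P$, whose exit data are $\tilde R\le R$ and $\tilde L$. At a common point, \eqref{eq:tri} holds with $\omega_1=\omega_2$. This forces $|L'-\tilde L|\ll\lambda/\tilde R$. Otherwise Lemma \ref{lem:fin}(i) would contradict \eqref{eq:tri} when $r$ is a large constant multiple of $\lambda/|L'-\tilde L|$; note that this $r$ tends to infinity with $k$. Hence $\tilde y$ lies in the enlarged tube
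\[
\{y+(a,L'a+c):|a|\le2R,\ |c|\le C\lambda\}.
\]
On this tube $d_*(c)\ge2\lambda$. By \eqref{eq:flat} and \eqref{eq:P}, the part of $P$ in it has volume $o(1)$ times that of the core of $y$.

Among the points of $P$ in a large box, select a maximal family with disjoint cores, in decreasing order of exit scale. The enlarged tubes of the selected points cover all the points of $P$ in the box. So the volume of $P$ in the box is at most $o(1)$ times the volume of $Q$ in a bounded neighbourhood of the box. Integrate over the orbits, and let the box grow. We obtain $(\mu\times\mu)(P)\le o(1)\,(\mu\times\mu)(Q)$. For large $k$, this contradicts \eqref{eq:P} and \eqref{eq:Qbound}.
\end{proof}

\begin{proposition}\label{prop:null}
We have $(\mu\times\mu)(P_\infty)=0$.
\end{proposition}

\begin{proof}
Let $\mu'$ denote an $A$-ergodic component of $\mu$, and $\sigma'$ the spectral measure of $\Xi$ on $A^*$ for $\mu'$. We claim that, for almost every component,
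\begin{equation}\label{eq:noatom}
\sigma'\{\chi\in A^*:\zeta\in\cN_\chi^A\cup\{\chi\}\}=0\qquad\text{for every }\zeta\ne0 .
\end{equation}
Decompose $\Xi=\sum\Xi_I$ according to a finite partition of the directions into intervals. By Proposition \ref{prop:A}(i), only the intervals that meet $S(\zeta)$ contribute to the set in \eqref{eq:noatom}. By Lemma \ref{lem:wick}, the mean of $\sum_I\|\Xi_I\|_{L^2(\mu')}^4$ is $\ll\sum_I\sigma\{t\in I\}^2$. Along a suitable sequence of partitions we therefore have $\max_I\|\Xi_I\|_{L^2(\mu')}\to0$ almost surely. This proves the claim.

Suppose that some section $E=\{\omega:(\omega,\omega')\in P_\infty\}$ has positive measure. Choose a typical $\omega\in E$, with component $\mu'$. The set of $b\in A$ with $T_b\omega\in E$ has positive density. For each such $b$, compare the orbits of $\omega$ and $T_b\omega$ with that of $\omega'$. We obtain $\psi_ba=L_ba+b$, with $L_b\in H$ and $|L_b-I|\le5/k$, such that
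\[
\limsup_{R\to\infty}\mathcal D_R(\omega,\omega;\psi_b)\le3\epsilon .
\]

For $r\ge k$, let $\mathcal S_r$ be the set of maps $\psi a=La+b$ with $L\in H$ such that
\[
|L-I|\le5/k,\qquad|b|\le r/k,\qquad\mathcal D_R(\omega,\omega;\psi)\le4\epsilon\quad\text{for all }R\ge r .
\]
Then $\mathcal S_r$ is closed under commutators. The first two conditions are immediate. For the third, take $\psi_1,\psi_2\in\mathcal S_r$ and $R\ge r$, and let $k\to\infty$. By Proposition \ref{prop:drift}, the limit joinings for the pair $(\mathrm{id},\psi_j)$ are graphs of elements $z_j(g)$ within $O(\epsilon)$ of the identity. A fixed word $\psi$ in $\psi_1,\psi_2$ tends to the identity after rescaling by $R$. So the pair $(\psi,\psi_j\psi)$ has the same limit joinings. In the joint limit, $[\psi_1,\psi_2]$ therefore corresponds to a commutator of $z_1(g)$ and $z_2(g)$. Hence $\mathcal D_R(\omega,\omega;[\psi_1,\psi_2])\le C\epsilon^2+o(1)<4\epsilon$.

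Moreover, an element of $\mathcal S_r$ with $|b|\le1/2$ and $|L-I|\le1/(2r)$ has $L=I$. Otherwise Lemma \ref{lem:fin}(i), at $R=1/(2|L-I|)$, would give $\mathcal D_R>4\epsilon$.

Suppose first that some $L_b\ne I$. Choose finitely many $\psi_b$ whose linear parts have the same linear span as all the $L_b$, including one with $L_b\neq I$. They lie in a common $\mathcal S_r$. Taking a commutator with one of them multiplies $|L-I|+|b|/r$ by $O(1/k)$. So all sufficiently long iterated commutators have linear part $I$. Take a longest one with non-trivial linear part, say $\psi_*a=L_*a+b_*$. Then $L_*$ commutes with every $L_b$. Put $\Upsilon=L_*-I$. The maps $\psi_*\psi_b$ and $\psi_b\psi_*$ differ by the translation
\[
c(b)=\Upsilon b-(L_b-I)b_* .
\]
If instead every $L_b=I$, put $\Upsilon=I$ and $c(b)=b$. In either case $c(b)-\Upsilon b$ is bounded. The triangle inequality and the ergodic theorem give
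\begin{equation}\label{eq:period}
\int|e(\chi(c(b)))-1|^2\,d\sigma'(\chi)\ll\epsilon^2
\end{equation}
for a set of $b$ of positive density.

The image of $\sigma'$ under $\Upsilon^T$ has no non-zero atom. For $\Upsilon=I$, this is contained in \eqref{eq:noatom}. Otherwise write $L_*=e^B$ with $B\in\fh$ small. A non-zero atom of $\Upsilon^T\chi$ would give a non-zero atom of $B^T\chi\in\cN^A_\chi$, again contrary to \eqref{eq:noatom}.

Let $\Sigma=\{\chi:\Upsilon^T\chi\ne0\}$. By Wiener's lemma, $\int_\Sigma e(\chi(\Upsilon b+c))\,d\sigma'$ tends to zero as $b\to\infty$ outside a set of density zero. By equicontinuity, this is uniform for bounded $c$. So \eqref{eq:period} gives $\sigma'(\Sigma)\ll\epsilon^2$. On the other hand, apply Lemma \ref{lem:fin}(i) to the translation by a unit vector $c$ in the range of $\Upsilon$. It gives
\[
4\sigma'(\Sigma)\ge\int|e(\chi(c))-1|^2\,d\sigma'\gg1 .
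\]
This is a contradiction for small $\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We return to the setting of Section \ref{sec:mom}. The Fourier transform of the disc of radius $x$, at a frequency of length $r\gg1$, is
\[
\pi^{-1}x^{1/2}r^{-3/2}\cos(2\pi xr-3\pi/4)+O(x^{-1/2}r^{-5/2}).
\]
Poisson summation and Parseval's identity in $\alpha$ therefore give, in $L^2$,
\[
\frac{\Delta_\Lambda(x+\delta)-\Delta_\Lambda(x)}{\sqrt{2\pi x\delta}}=2\Re F(w_0)+O(X^{-1}\delta^{-1/2}),\qquad w_0(z)=\frac{e^{-3\pi i/4}(e(|z|)-1)}{(2\pi|z|)^{3/2}} .
\]
Here $2\|w_0\|_2^2=1$. Since $|w_0(z)|^2\ll\min(|z|^{-1},|z|^{-3})$, we have $\E|F(w_0-w)|^2\to\|w_0-w\|_2^2$ for every $w\in C_c^\infty(\R^2\setminus\{0\})$. So it suffices to treat $2\Re F(w)$ for such $w$, with limiting variance $2\|w\|_2^2$.

Take $D=4$, and identify $q\in V$ with the function
\[
z\mapsto|z|\,(1+t^2)^{-2}q(t),\qquad t=\tan(\tfrac12\arg z).
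\]
Then $V$ is spanned by $|z|$, the linear forms $\beta\cdot z$, and the functions $(Sz\cdot z)/|z|$ with $S$ symmetric and traceless. Evaluation at almost every $z$ is a point of $\mathcal C$ with $\eta>0$. Consider the process
\[
G_X(q):=F(w\,e(q)),\qquad q\in V .
\]
Translations of $q$ by $s|z|$, by $\beta\cdot z$ and by $(Sz\cdot z)/|z|$ are produced, respectively, by the substitutions
\[
x\mapsto x+\delta s,\qquad\alpha\mapsto\alpha+\delta\gamma^{-1}\beta,\qquad\gamma\mapsto e^{-\delta S/x}\gamma .
\]
The first two are exact, and the third has error $O(\delta/X)$ in $L^2$. Each changes the law of $(x,\gamma,\alpha)$ by $o(1)$ in total variation. Hence every subsequential limit $G$ of $G_X$, in finite-dimensional distributions, is stationary.

By Proposition \ref{prop:mom} and Fatou's lemma, each combination $f=\sum c_jG(q_j)$ satisfies
\begin{equation}\label{eq:limit}
\E|f|^2=\int_{\R^2}\Big|w(z)\sum_jc_je(q_j(z))\Big|^2dz,\qquad\E|f|^4\le2(\E|f|^2)^2 .
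\end{equation}
Thus $2\Re G$ is a diffuse field, and $G$ is its spectral projection to $\{\eta>0\}$. By Lemma \ref{lem:wick} and Theorem \ref{thm:rigid}, $G$ is a circular complex Gaussian process on almost every ergodic component. Therefore
\[
\E|f|^4=2\,\E\big[\E(|f|^2\mid\cI)^2\big].
\]
By \eqref{eq:limit}, the conditional variance of each $f$ is constant. So $G$ is the circular Gaussian process with the covariance \eqref{eq:limit}, and $G_X$ converges to it.

Let $\phi$ be a bounded Lipschitz function. For a fixed integer $U$, the mean of $\phi(2\Re F(w))$ over $x\in[X,2X]$ differs by $o(1)$ from the mean of
\[
\frac1U\sum_{s=1}^U\phi\big(2\Re G_X(s|z|)\big).
\]
The covariances of the Gaussian sequence $G(s|z|)$ tend to zero, so this sequence is ergodic. Hence the last display converges in $L^1$ to $\E\,\phi(2\Re G(0))$, as $X\to\infty$ and then $U\to\infty$. The uniform measure on $[1,2]$ times Haar measure on a compact set is dominated by a multiple of an admissible smooth density. So the mean over $x$ converges to the Gaussian expectation in $L^1$, locally in $(\gamma,\alpha)$.

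It therefore converges in probability for every absolutely continuous distribution of $(\gamma,\alpha)$. The normal distribution function is continuous, so finitely many functions $\phi$ control the supremum over $y$ to any given accuracy. This completes the proof. \qed

\section{Individual lattices}

Theorem \ref{thm:main} is a statement in measure, and the proof gives no rate of convergence. It does not decide the conjecture for a prescribed lattice such as $\Z^2$, nor the corresponding question for a fixed $L$-function. In those problems only the radius varies, and the spectrum of the limiting process fills an interval. Varying only the centre or only the shape, in addition to the radius, leads to a cone with $D=2$, where Lemma \ref{lem:wick} and Proposition \ref{prop:A}(ii) are unavailable. These cases remain open for polynomially small widths.

\end{document}
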